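\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ep}{\epsilon}
\numberwithin{equation}{section}

\title{Constructing static spacetimes with many black holes and negative cosmological constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We insert small Reissner--Nordstr\"om black holes of arbitrary subextremal charge into a nondegenerate static solution of the Einstein--Maxwell equations with negative cosmological constant. The result is an exact static solution with regular horizons and unchanged data at infinity. It follows that there are static asymptotically anti-de Sitter spacetimes with any number of black holes, all having the round conformal infinity and the same arbitrarily small electric potential at infinity. We also obtain static vacuum spacetimes with any number of spherical black holes and any given flat torus at infinity. In particular, the number of topological types of Poincar\'e--Einstein fillings of a flat 3-torus can be arbitrarily large.
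\end{abstract}

\section{Introduction}

Let $\Sigma$ be a 3-manifold, and consider on $\R\times\Sigma$ a static metric $-V^2dt^2+g$ with electromagnetic potential $\phi\,dt$. The Einstein--Maxwell equations with cosmological constant $-3$ are
\begin{equation}\label{static}
\begin{split}
&\Delta V=3V+V^{-1}|d\phi|^2,\qquad \dv(V^{-1}\nabla\phi)=0,\\
&\Ric=V^{-1}\nabla^2V-3g+V^{-2}\left(|d\phi|^2g-2\,d\phi\otimes d\phi\right).
\end{split}
\end{equation}
A black hole is represented by its horizon. This is a compact boundary component of $\Sigma$ on which $V=0$, $\phi$ is constant, and $|dV|$ is a positive constant, the surface gravity.

We recall that without cosmological constant, a static asymptotically flat solution has at most one such horizon \cite{bm,ma}. The situation is expected to be different for \eqref{static}. An electric field imposed at infinity should be able to hold several charged black holes apart \cite{aadp,hisw,bs}. In vacuum, localized black holes, known as plasma balls, should be able to rest at the bottom of the Horowitz--Myers soliton \cite{amw,ft}. These predictions rest on physical arguments and numerical solutions. As far as we know, existence has not been proved in either case.

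In this article, we prove both in four spacetime dimensions, for black holes of small size. Fix a small number $\lambda\neq0$. We show in Theorem \ref{round} that for every $N$ there are solutions of \eqref{static} with $N$ black holes, whose conformal metric and potential at infinity are exactly
\[ -dt^2+d\theta^2+\sin^2\theta\, d\varphi^2\quad\text{and}\quad \phi=\lambda\cos\theta. \]
There are no struts and no matter other than the Maxwell field. In Theorem \ref{torus} we show that for every flat 2-torus and every $N$, there are static vacuum solutions with this torus at infinity and $N$ spherical horizons.

Both are consequences of a gluing result, Theorem \ref{gluing}. We place a Reissner--Nordstr\"om solution with mass $m$ and charge $q$, scaled down by a small factor, at a point $p$ of a background $(g_0,V_0,\phi_0)$. The linearized equation on the black hole has a three-dimensional cokernel, associated with translations. To leading order, the resulting obstruction is a multiple of
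\[ d(mV_0+q\phi_0)(p), \]
the force on a test particle at rest at $p$. It is removed either by moving $p$ or by symmetry.

The construction is related to earlier work as follows.

1) Anderson--Chru\'sciel--Delay \cite{acd}, Chru\'sciel--Delay \cite{cd} and Chru\'sciel--Delay--Klinger \cite{cdk} construct static and stationary solutions by varying the data at infinity of a known one. This does not change the number of horizons. We use their method to produce the background for Theorem \ref{round}.

2) Horowitz--Iqbal--Santos--Way \cite{hisw} and Biggs--Santos \cite{bs} find numerically one and two black holes held by an electric field. Dias--Gibbons--Santos--Way \cite{dgsw} find numerically static binaries with positive cosmological constant. The idea of locating the black holes at equilibria of test particles is taken from these works.

3) Hintz \cite{h} glues small Kerr black holes along timelike geodesics in vacuum spacetimes, on compact intervals of time. Our black holes may be charged, and the solutions are exactly static and extend to infinity. Reading off the force from a flux integral goes back to Einstein--Infeld--Hoffmann \cite{eih}. Solving modulo a finite-dimensional obstruction is the usual procedure in Einstein gluing; see for example Biquard \cite{b2}.

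Throughout the paper, $C^k$ stands for the H\"older space $C^{k,1/2}$, and an estimate written with $O(\cdot)$ includes the corresponding scale-invariant estimates for derivatives.

\section{The static equations in Bianchi gauge}

In this section, we write \eqref{static} as an elliptic system and define the class of backgrounds. We replace $(g,V,\phi)$ by the Riemannian pair
\[ \Theta=(G,A),\qquad G=V^2d\tau^2+g,\qquad A=\phi\,d\tau. \]
With $F=dA$ and $|F|^2=F_{\alpha\beta}F^{\alpha\beta}$, define
\[ \E^\ell(\Theta)=\left(2\Ric_G+6\ell^2G+4F_{\alpha\gamma}F_\beta{}^\gamma-|F|^2G,\ \ d^*F\right),\qquad \E=\E^1. \]
Then \eqref{static} is the equation $\E(\Theta)=0$. \emph{Rescaling by $\ell$} means replacing $\Theta$ by $(\ell^{-2}G,\ell^{-1}A)$. This turns $\E$ into $\E^\ell$ and multiplies its pointwise norm by $\ell^2$. It preserves the pointwise norm of a variation $w=(h,a)$ of $\Theta$.

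All fields are \emph{static}. This means that they are independent of $\tau$, that symmetric tensors and vector fields are even under $\tau\mapsto-\tau$, and that $A$, $a$ and $d^*F$ are odd. In particular $a=\dot\phi\,d\tau$ and $d^*a=0$. Vector fields are identified with even 1-forms.

Near a spherical horizon of surface gravity $\kappa$, we give $\tau$ the period $2\pi/\kappa$, collapse the circles over the horizon, and subtract from $\phi$ its value there. The horizon is \emph{regular} if $\Theta$ is smooth on the resulting neighborhood of $\{0\}\times S^2$ in $\R^2\times S^2$. This is the usual condition for a smooth bifurcate Killing horizon. Smoothness and norms near a horizon always refer to this 4-manifold. As nothing depends on $\tau$, the periods at different horizons need not agree.

Let $\beta h=-\dv h+\frac12d\tr h$, and let $\delta^*\omega$ be the symmetric part of $\nabla\omega$. For a pair $f=(f_1,f_2)$, put $Bf=\beta f_1-4F(\cdot,f_2)$. The Bianchi and Ricci identities give, for every $\Theta$,
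\begin{equation}\label{bianchi}
B\,\E^\ell(\Theta)=0,\qquad P:=2\beta\delta^*=\nabla^*\nabla-\Ric.
\end{equation}
We use the Bianchi gauge \cite{b1}. Given a reference pair $\bar\Theta=(\bar G,\bar A)$, set
\begin{equation}\label{gauged}
\F(w)=\E^\ell(\bar\Theta+w)+\left(2\delta^*_{\bar G+h}\,\beta_{\bar G}h,\ 0\right).
\end{equation}
By \eqref{bianchi},
\begin{equation}\label{gaugeeq}
\F(w)=0\quad\text{implies}\quad P_{\bar G+h}(\beta_{\bar G}h)=0.
\end{equation}
Thus a zero of $\F$ solves the original equation whenever $P_{\bar G+h}$ is injective.

The linearization of $\F$ at $w=0$ has the form
\[ Lw=\nabla^*\nabla w+F*\nabla w+(\mathrm{Rm}+\nabla F+F*F+\ell^2)*w. \]
If $\bar\Theta$ is a solution, differentiating \eqref{bianchi} gives
\begin{equation}\label{linbianchi}
B(Lw)=P(\beta h).
\end{equation}

Now let $\Sigma$ be the interior of a compact connected manifold with boundary defining function $\rho$. A \emph{background} is a smooth solution $\Theta_0$ on $\Sigma$ with $V_0>0$ and
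\[ G_0=\widehat G+O(\rho^{5/2}),\qquad F_0=O(\rho^{3/2}). \]
Here $\widehat G$ is a static asymptotically hyperbolic metric with a smooth conformal compactification, and norms and derivatives are those of $\widehat G$. We call $\Theta_0$ \emph{nondegenerate} if the operators
\[ L_0:\rho^{5/2}C^4\oplus\rho^{3/2}C^4\to\rho^{5/2}C^2\oplus\rho^{3/2}C^2,\qquad P_0:\rho^{5/2}C^2\to\rho^{5/2}C^0 \]
are isomorphisms on static fields. The nonlinear map $\F$ is smooth near zero between the same spaces as $L_0$, because the terms quadratic in $F$ are $O(\rho^3)$. For a variation in this space, $\rho^2G$ remains twice continuously differentiable up to infinity with the same boundary value, and $\phi$ changes by $O(\rho^{1/2})$. The data at infinity are therefore unchanged.

\begin{lemma}\label{nondeg}
A background with $\phi_0=0$, $G_0=\widehat G$, and nonpositive sectional curvature is nondegenerate.
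\end{lemma}

\begin{proof}
Give $\tau$ any period. Then $L_0$ is the direct sum of $\Delta_L+6$ on symmetric tensors, where $\Delta_L$ is the Lichnerowicz Laplacian, and the Hodge Laplacian on 1-forms. Also $P_0=\nabla^*\nabla+3$.

By Lee \cite[Theorem C and Propositions D--F]{l}, these three operators are Fredholm of index zero from $\rho^\mu C^{k+2}$ to $\rho^\mu C^k$ when $|\mu-\frac32|$ is less than $\frac32$, $\frac12$ and $\frac52$, respectively. Their kernels equal their $L^2$ kernels. By self-adjointness, each image is the annihilator of the kernel. After averaging over translations and reflections of $\tau$, it suffices to show that the static $L^2$ kernels vanish.

For $\Delta_L+6$, the $L^2$ kernel vanishes under nonpositive curvature \cite[Theorem A]{l}, the trace part being a positive operator. The operator $P_0$ is positive. Finally, an $L^2$ harmonic form $\dot\phi\,d\tau$ is closed, so $\dot\phi$ is constant. It is zero since $d\tau\notin L^2$.
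\end{proof}

\section{Static perturbations of a Reissner--Nordstr\"om black hole}\label{RN}

In this section, we take $\ell=0$ and determine the image of $L$ on a single black hole. Let $|q|<m$ and $\sigma=\sqrt{m^2-q^2}$. For $y\in\R^3$, write $s=|y|$ and $r=s+m$. The Reissner--Nordstr\"om solution is defined on $\{s\geq\sigma\}$ by
\[ V^2=\frac{s^2-\sigma^2}{r^2},\qquad g=V^{-2}ds^2+r^2g_{S^2},\qquad \phi=\frac qr. \]
Its horizon $s=\sigma$ is regular, with surface gravity $\kappa(m,q)=\sigma/(m+\sigma)^2$.

Away from the horizon we also describe a static pair by the triple $T=(\gamma,U,\phi)$, where $\gamma=V^2g$ and $U=\log V$. For the present solution,
\begin{equation}\label{expansion}
\gamma=ds^2+(s^2-\sigma^2)g_{S^2},\qquad U=-\frac ms+O(s^{-2}),\qquad \phi=\frac qs+O(s^{-2}).
\end{equation}
Denote by $C^k_\delta$ the scale-invariant H\"older space of static fields that are $O(s^{-\delta})$.

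\begin{lemma}\label{vector}
Let $0<\delta<1$. As maps from $C^{k+2}_\delta$ to $C^k_{\delta+2}$, $L$ is Fredholm of index zero and $P$ is an isomorphism.
\end{lemma}

\begin{proof}
The radial equation $-r^{-2}((s^2-\sigma^2)f')'=s^{-2-\delta}$ has a positive solution that is regular at the horizon and comparable to $s^{-\delta}$. Using it as a barrier in Kato's inequality, and solving Dirichlet problems on an exhaustion, we see that $\nabla^*\nabla$ is an isomorphism.

Since $F=O(s^{-2})$ and $\mathrm{Rm}=O(s^{-3})$, the lower order terms of $L$ and $P$ are compact and gain one power of decay. Hence both operators have index zero, and their kernels do not depend on $\delta$.

Suppose $PX=0$. Taking $\delta>\frac12$, we may integrate by parts:
\begin{equation}\label{energy}
\int |\nabla X|^2-\Ric(X,X)=0.
\end{equation}
Write $X=\xi e_r+Y$, with $e_r$ the unit radial vector and $Y$ tangent to the spheres. The Ricci tensor of $G$ equals $-q^2/r^4$ on $e_r$ and $q^2/r^4$ on the spheres. In orthonormal components, regard $Y$ as a vector field on the unit sphere, with connection $D$. The angular derivatives contribute to $\int_{S^2}r^2|\nabla X|^2$ the amount
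\[ J(V)=\int_{S^2}|D\xi-VY|^2+|DY+V\xi\,\mathrm{Id}|^2. \]
The mean value of $\xi$ contributes a separate nonnegative term, so for a lower bound we may take it to be zero. Then $\int|D\xi|^2\geq2\int\xi^2$, and also $\int|DY|^2\geq\int|Y|^2$. Therefore
\begin{align*}
J(V)&=VJ(1)+(1-V)\int_{S^2}\left(|D\xi|^2+|DY|^2-V|Y|^2-2V\xi^2\right)\\
&\geq(1-V)^2\int_{S^2}|Y|^2.
\end{align*}
As $1-V\geq m/r\geq|q|/r$, this dominates the Ricci term in \eqref{energy}. Thus $\nabla_{e_r}X=0$, and $X=0$ by its decay.
\end{proof}

Fix a radial cutoff $\eta(y)$ that vanishes for $s\leq\sigma+1$ and equals $1$ for $s\geq\sigma+2$. For a constant vector $e\in\R^3$ we have $P(\eta e)=O(s^{-3})$. By Lemma \ref{vector}, there is a unique vector field $X_e$ with
\begin{equation}\label{Xe}
PX_e=0,\qquad X_e=e+O(s^{-3/4}).
\end{equation}

The next lemma is proved by a linearized form of Israel's argument \cite{i}.

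\begin{lemma}\label{kernel}
Every element of the kernel of $L$ in $C^4_{1/4}$ is a Lie derivative $\mathcal L_{X_e}\Theta$.
\end{lemma}

\begin{proof}
Let $Lw=0$. By \eqref{linbianchi} and Lemma \ref{vector}, $\beta h=0$, so $w$ solves the linearization of $\E^0=0$. We denote the variation of any quantity by a dot.

On $\{s>\sigma\}$, the equation $\E^0=0$ says that $\Phi=(V,\phi)$ is a harmonic map from $\gamma$ into the Lorentzian metric $\mathcal G=V^{-2}(dV^2-d\phi^2)$, and that $\Ric_\gamma=2\Phi^*\mathcal G$. For the black hole, $\Phi=c(u)$, where $c$ is a unit speed spacelike geodesic and
\[ u=\frac12\log\frac{s-\sigma}{s+\sigma},\qquad W:=|du|_\gamma=\frac{\sigma}{s^2-\sigma^2}=Z(u)^2,\qquad Z(u)=-\frac{\sinh u}{\sqrt\sigma}. \]
Write $\dot\Phi=\dot u\,c'+\psi\,n$, where $c'=(V',\phi')$, $n=(\phi',V')$, and the prime is $d/du$. The normal Jacobi equation along $c$ is $\psi''=\psi$. The linearized system therefore splits into
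\begin{equation}\label{max}
\Delta_\gamma\psi=W^2\psi
\end{equation}
and the linearization of
\begin{equation}\label{vacuum}
\Ric_\gamma=2\,du\otimes du,\qquad \Delta_\gamma u=0.
\end{equation}

We have $\psi=V^{-2}(V'\dot\phi-\phi'\dot V)$. At the horizon, $V'$ and $\dot V$ are $O(V)$, while $\phi'$ and $\dot\phi$ are $O(V^2)$. So $\psi\to0$ there. At infinity $\psi=O(s^{-1/4})$. The maximum principle for \eqref{max} gives $\psi=0$.

Next, the Bochner formula for a solution of \eqref{vacuum} reads
\[ \tfrac12\Delta_\gamma W^2=2W^4+\tfrac32|\nabla W|^2+\tfrac12|\nabla^\top W|^2+|S|^2, \]
where $\nabla^\top$ is the gradient along the level sets of $u$, and $S$ is the trace-free part of the restriction of $\nabla^2u$ to them. The last two terms vanish to second order at the black hole. Up to these terms, the formula is $\Delta_\gamma\sqrt W=W^2\sqrt W$. We also have $\Delta_\gamma Z(u)=W^2Z(u)$. Hence the variation $\zeta$ of $\sqrt W-Z(u)$ satisfies \eqref{max}.

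To find its boundary values, write $|dV|_g=H(V)$ on the black hole. Because $\psi=0$, the functional relation between $u$ and $V$ is preserved to first order. Thus, to first order, $W/Z(u)^2=|dV|_g/H(V)$, and
\[ \zeta=\frac Z2\left(\log\frac{|dV|_g}{H(V)}\right)^{\textstyle\cdot}. \]
Near the horizon, $H$ is a smooth positive function of $V^2$. For every smooth static metric on $\R^2\times S^2$ with the given period, $|dV|^2$ is a smooth invariant function equal to $\kappa^2$ on the horizon. The variation of the logarithm is therefore $O(V^2)$, while $Z=O(V^{-1})$. At infinity, $H$ is comparable to $s^{-2}$ and $d\log H/dV=O(s)$. There the variation of the logarithm is $O(s^{3/4})$, while $Z=O(s^{-1})$. So $\zeta\to0$ at both ends, and $\zeta=0$.

We now remove Lie derivatives from $w$ on $\{s>\sigma\}$. This does not affect $\psi$ or $\zeta$. A radial vector field makes $\dot u=0$, and then $\zeta=0$ gives $\dot\gamma_{ss}=0$. A vector field tangent to the spheres, found by integrating in $s$, removes the mixed components of $\dot\gamma$. What remains is
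\[ \dot\gamma=(s^2-\sigma^2)\,k(s), \]
where $k(s)$ is a symmetric tensor on $S^2$. The second equation in \eqref{vacuum} shows that $\partial_sk$ is trace-free. The Codazzi equation then shows that it is divergence-free. Such a tensor on $S^2$ vanishes.

By the Gauss equation, $k$ preserves the curvature of $g_{S^2}$ to first order. Write $k=\mathcal L_Yg_{S^2}+fg_{S^2}$. Then $(\Delta_{S^2}+2)f=0$, so $fg_{S^2}=-D^2f$ is a Lie derivative too. We conclude that $w=\mathcal L_X\Theta$ on $\{s>\sigma\}$ for a static vector field $X$.

The equation $\mathcal L_XG=h$ implies $\nabla^2X=\mathrm{Rm}*X+\nabla h*G$. This is a linear system for $(X,\nabla X)$ with smooth coefficients on $\R^2\times S^2$. Since the horizon has codimension two, $(X,\nabla X)$ extends across it as a Lipschitz field, and then smoothly by the same system.

Integrating the system along rays gives $|X|\leq Cs$ and $|\nabla X|\leq C$, and then $\partial^2X=O(s^{-5/4})$. Hence $\partial X$ tends to a constant matrix, which is skew because $h\to0$. After subtracting a rotation, which preserves $\Theta$, we have $X=O(s^{3/4})$. Since $PX=\beta h=0$, the Euclidean Laplacian of $X$ is $O(s^{-9/4})$. It follows that $X=e+O(s^{-1/4})$ for a constant $e$, and $X=X_e$ by Lemma \ref{vector}.
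\end{proof}

For a pair $f=(f_1,f_2)$, let $\bar f_1=f_1-\frac12(\tr f_1)G$ and define
\[ I_e(f)=\int_{s>\sigma}\left[\langle\bar f_1,\nabla X_e\rangle-4F(X_e,f_2)\right]V\,dv_g. \]
By \eqref{Xe},
\begin{equation}\label{Ibound}
|I_e(f)|\leq C|e|\int s^{-7/4}|f|\,V\,dv_g.
\end{equation}
For $b,c\in\R^3$, let $E_{b,c}$ be the variation of $\E^0$ when the triple $T$ is varied by $\eta\cdot(0,\,b\cdot y,\,c\cdot y)$. This variation represents uniform gravitational and electric fields far from the black hole. In coordinates, $\E^0$ has the form
\begin{equation}\label{form}
\E^0=\mathcal A(T)\,\partial^2T+\mathcal B(T)(\partial T,\partial T),
\end{equation}
so $E_{b,c}=O(s^{-2})$.

\begin{lemma}\label{force}
We have
\begin{equation}\label{forceeq}
I_e(E_{b,c})=-16\pi\,(mb+qc)\cdot e.
\end{equation}
The image of $L:C^4_{1/4}\to C^2_{9/4}$ has codimension three, and consists of the $f$ with $I_e(f)=0$ for all $e$.
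\end{lemma}

\begin{proof}
With $\nu$ the outward unit normal, integration by parts gives
\begin{equation}\label{parts}
I_e(f)=\lim_{R\to\infty}\left[\int_{s<R}\langle Bf,X_e\rangle\,V\,dv_g+\int_{s=R}\bar f_1(\nu,X_e)\,V\,dS_g\right].
\end{equation}
For $f=E_{b,c}$, the first integral vanishes by \eqref{bianchi}. For any static pair, the spatial components of the trace reversal of the first entry of $\E^0$ are
\[ 2\left(\Ric_\gamma-\tfrac12R_\gamma\gamma\right)-4\left(dU\otimes dU-\tfrac12|dU|_\gamma^2\gamma\right)+4V^{-2}\left(d\phi\otimes d\phi-\tfrac12|d\phi|_\gamma^2\gamma\right). \]
We vary this with $\gamma$ fixed. By \eqref{expansion}, $dU=ms^{-2}ds+O(s^{-3})$ and $d\phi=-qs^{-2}ds+O(s^{-3})$. Hence
\[ \bar f_1(\nu,\cdot)=-4s^{-2}(mb+qc)+O(s^{-3}), \]
which proves \eqref{forceeq}.

For $f=Lw$, use \eqref{linbianchi} in \eqref{parts} and move $P$ onto $X_e$. All boundary terms are $O(R^{-1/4})$, so $I_e(Lw)=0$.

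If $I_e$ vanishes on compactly supported fields, then $I_e(E_{b,0})=0$ for all $b$ by \eqref{Ibound}, and $e=0$ by \eqref{forceeq}. So the $I_e$ give three independent conditions on the image. By Lemmas \ref{vector} and \ref{kernel}, its codimension is at most three.
\end{proof}

Choose a three-dimensional $O(3)$-invariant complement $\mathcal C$ of this image, consisting of smooth compactly supported fields. For example, multiply the fields representing the $I_e$ in $L^2$ by a radial cutoff that equals $1$ on a large compact set. There is then a bounded linear map $\mathcal R:C^2_{9/4}\to C^4_{1/4}$ with
\begin{equation}\label{modelinverse}
L\mathcal Rf-f\in\mathcal C.
\end{equation}
By averaging, we take $\mathcal R$ to commute with $O(3)$.

\section{Inserting black holes into a background}

Let $\Theta_0$ be a nondegenerate background, and fix $(m_j,q_j)$ with $|q_j|<m_j$ for $j=1,\dots,N$. The objects of Section \ref{RN} belonging to $(m_j,q_j)$ carry the subscript $j$. Let $p=(p_1,\dots,p_N)$ range over a small compact neighborhood of a configuration of distinct points of $\Sigma$. All estimates below are uniform in $p$.

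\subsection{The approximate solution}

Put $v_j=V_0(p_j)$. Near $p_j$, subtract $\phi_0(p_j)$ from $\phi_0$ and rescale $\Theta_0$ by $v_j$. Let $T_0=(\gamma,U,\phi)$ be the resulting triple, written in normal coordinates $x$ of $\gamma$ at $p_j$. With $T_\flat=(\delta_{ik},0,0)$, we have
\[ T_0(x)=T_\flat+(0,\,b_j\cdot x,\,c_j\cdot x)+O(|x|^2), \]
where, in these coordinates,
\begin{equation}\label{bc}
m_jb_j+q_jc_j=v_j^{-1}\,d(m_jV_0+q_j\phi_0)(p_j).
\end{equation}
Fix $d>0$ so small that the coordinate balls $\{|x|\leq3d\}$ are disjoint and $T_0$ is close to $T_\flat$ on them. Let $\chi(x)$ be a radial cutoff equal to $1$ for $|x|\leq d$ and to $0$ for $|x|\geq2d$.

Let $\Sigma_\ep$ be $\Sigma$ with the balls $\{|x|<\ep\sigma_j\}$ removed. Define $\Theta_\ep$ to be $\Theta_0$ outside the coordinate balls. In the $j$-th ball, with the same normalization as $T_0$, its triple has the components
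\begin{equation}\label{approx}
T_\ep(x)=T_\flat+\eta_j(x/\ep)\left(T_0(x)-T_\flat\right)+\chi(x)\left(T_j(x/\ep)-T_\flat\right).
\end{equation}
The $j$-th \emph{inner picture} is obtained by rescaling $\Theta_\ep$ by $\ep v_j$ and using the coordinates $y=x/\ep$ and $\tau/\ep$. In this picture $\Theta_\ep=\Theta_j$ near the horizon. Thus $\Theta_\ep$ has regular horizons, with surface gravities $\kappa(m_j,q_j)/\ep$.

\begin{lemma}\label{error}
The error $\E(\Theta_\ep)$ is supported in the balls $\{|x|\leq2d\}$. In the $j$-th inner picture, for $s\leq2d/\ep$,
\[ \Theta_\ep-\Theta_j=O(\ep s),\qquad \E^{\ep v_j}(\Theta_\ep)=O(\ep s^{-2}). \]
Moreover $\ep^{-1}\E^{\ep v_j}(\Theta_\ep)\to E_{b_j,c_j}$ locally uniformly as $\ep\to0$.
\end{lemma}

\begin{proof}
The first estimate is immediate from \eqref{approx}. On a bounded set,
\[ T_\ep=T_j+\ep\,\eta_j\cdot(0,\,b_j\cdot y,\,c_j\cdot y)+O(\ep^2), \]
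and the cosmological term is $O(\ep^2)$. This gives the convergence, and the second estimate for bounded $s$.

For large $s$, write $T_\ep=T_\flat+\mathbf p+\chi\mathbf q$, with $\mathbf p=O(\ep s)$ and $\mathbf q=O(s^{-1})$. Here $T_\flat+\mathbf p$ solves $\E^{\ep v_j}=0$, while $T_\flat+\mathbf q$ and $T_\flat$ solve $\E^0=0$. Where $\chi=1$, the error is therefore
\[ \E^0(T_\flat+\mathbf p+\mathbf q)-\E^0(T_\flat+\mathbf p)-\E^0(T_\flat+\mathbf q)+\E^0(T_\flat)+O(\ep^2s^{-1}). \]
By \eqref{form}, the mixed difference is $O(\ep s\cdot s^{-1}\cdot s^{-2})$. Where $\chi\neq1$, $s$ is comparable to $\ep^{-1}$, and $T_\ep$ differs from an exact solution by $O(\ep)$. The error is again $O(\ep s^{-2})$.
\end{proof}

\subsection{The linearized equation}

Let $\varrho$ be a positive smooth function on $\Sigma\setminus\{p_1,\dots,p_N\}$, equal to $|x|$ for $|x|\leq2d$ and constant near infinity. Denote by $\|w\|_k$ the H\"older norm of order $k$ at the scale $\varrho$ with respect to $G_\ep$, weighted so that $\|w\|_k\leq1$ corresponds to
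\[ |h|\leq(\ep/\varrho)^{1/4}\rho^{5/2},\qquad |a|\leq(\ep/\varrho)^{1/4}\rho^{3/2}. \]
Vector fields have the same weight as $h$. For right hand sides we use $\|f\|'_k=\|\varrho^2f\|_k$. In an inner picture, these norms are uniformly equivalent to those of $C^k_{1/4}$ and $C^k_{9/4}$. Lemma \ref{error} gives
\begin{equation}\label{errornorm}
\|\E(\Theta_\ep)\|'_2\leq C\ep^{3/4}.
\end{equation}
Let $L_\ep$ and $P_\ep$ be the operators of $\Theta_\ep$. We regard $\mathcal C_j$ as a space of fields on $\Sigma_\ep$ through the $j$-th inner picture.

\begin{lemma}\label{linear}
There is a constant $C$ such that, for all small $\ep$, there is a linear map $\mathcal R_\ep$ with
\[ L_\ep\mathcal R_\ep f-f\in\mathcal C_1\oplus\dots\oplus\mathcal C_N,\qquad \|\mathcal R_\ep f\|_4\leq C\|f\|'_2. \]
Moreover $\|\omega\|_2\leq C\|P_\ep\omega\|'_0$ for every static vector field $\omega$ with $\|\omega\|_2<\infty$.
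\end{lemma}

\begin{proof}
We first note that $L_0$ and $P_0$ remain isomorphisms on $\Sigma\setminus\{p_1,\dots,p_N\}$ if solutions may grow like $|x|^{-1/4}$ and right hand sides like $|x|^{-9/4}$. Indeed, the Newtonian potential is bounded between these weighted spaces. On a small punctured ball, each operator is a small perturbation of a multiple of the Euclidean Laplacian. We can thus solve near the punctures, and after cutting off, nondegeneracy solves for the remainder. A kernel element with growth $|x|^{-1/4}$ is a distributional solution across the punctures. It is therefore smooth, and hence zero.

Choose a partition of unity $\theta_0+\theta_1+\dots+\theta_N=1$, where for $j\geq1$ the function $\theta_j$ equals $1$ for $|x|\leq\ep^{3/5}$ and vanishes for $|x|\geq\ep^{2/5}$. Choose also cutoffs $\tilde\theta_j$, $j\geq0$, equal to $1$ on the support of $\theta_j$. We require that $\tilde\theta_0$ vanishes for $|x|\leq\ep^{4/5}$, and that $\tilde\theta_j$ is supported in $\{|x|\leq\ep^{1/5}\}$ for $j\geq1$. Taking all of them to be fixed functions of $\log|x|/\log\ep$, their derivatives at the scale $\varrho$ are $O(|\log\ep|^{-1})$.

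On the support of $\tilde\theta_0$, we have $\Theta_\ep-\Theta_0=O(\ep^{1/5})$. On the support of $\tilde\theta_j$, we have $\Theta_\ep-\Theta_j=O(\ep^{1/5})$ in the inner picture, and the cosmological term has operator norm $O(\ep^{2/5})$. With $\mathcal R_j$ from \eqref{modelinverse} applied in the inner picture, set
\[ \mathcal Sf=\tilde\theta_0L_0^{-1}(\theta_0f)+\sum_{j\geq1}\tilde\theta_j\mathcal R_j(\theta_jf). \]
This operator is uniformly bounded. Modulo $\bigoplus\mathcal C_j$, we have $L_\ep\mathcal Sf=f+\mathcal Kf$, where $\mathcal K$ consists of the commutators with the cutoffs and the differences between $L_\ep$ and the model operators. Hence $\|\mathcal K\|=O(|\log\ep|^{-1})$, and we take $\mathcal R_\ep=\mathcal S(1+\mathcal K)^{-1}$.

For the last assertion, apply the inverse of $P_0$ to estimate $\theta_0\omega$, and Lemma \ref{vector} to estimate each $\theta_j\omega$. The same comparisons give
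\[ \|\omega\|_2\leq C\|P_\ep\omega\|'_0+C|\log\ep|^{-1}\|\omega\|_2. \]
The last term is absorbed for small $\ep$.
\end{proof}

\subsection{Solving the static equations}

\begin{theorem}\label{gluing}
Let $\Theta_0$ be a nondegenerate background, let $|q_j|<m_j$, and let $p_1^*,\dots,p_N^*$ be distinct points of $\Sigma$. Suppose one of the following holds.

\noindent (1) Each $p_j^*$ is a nondegenerate critical point of $m_jV_0+q_j\phi_0$.

\noindent (2) A compact group of symmetries of $(g_0,V_0,\phi_0)$ permutes the triples $(p_j^*,m_j,q_j)$, and the stabilizer of each $p_j^*$ fixes no nonzero tangent vector at $p_j^*$.

Then for every sufficiently small $\ep>0$, there is a smooth solution of \eqref{static} on the complement of $N$ open balls in $\Sigma$, with $V>0$ in the interior. The boundary spheres are regular horizons of surface gravity $\kappa(m_j,q_j)/\ep$, and at infinity
\[ G-G_0=O(\rho^{5/2}),\qquad \phi-\phi_0=O(\rho^{1/2}). \]
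As $\ep\to0$, the solution converges to $\Theta_0$ away from the points $p_j^*$. In the $j$-th inner picture, it converges to the Reissner--Nordstr\"om solution with parameters $(m_j,q_j)$. If $\phi_0=0$ and all $q_j=0$, then $\phi=0$.
\end{theorem}

\begin{proof}
Take $\bar\Theta=\Theta_\ep$ in \eqref{gauged}, and write $\F(w)=\E(\Theta_\ep)+L_\ep w+Q(w)$. The geometry of $\Theta_\ep$ is uniformly bounded at the scale $\varrho$, and so is the factor $\ep/\varrho$. Thus for small $w,w'$,
\[ \|Q(w)-Q(w')\|'_2\leq C\left(\|w\|_4+\|w'\|_4\right)\|w-w'\|_4. \]
By \eqref{errornorm} and Lemma \ref{linear}, the map $w\mapsto-\mathcal R_\ep(\E(\Theta_\ep)+Q(w))$ is a contraction on a ball of radius $C\ep^{3/4}$. Its fixed point satisfies
\begin{equation}\label{projected}
\F(w)=z_1+\dots+z_N,\qquad z_j\in\mathcal C_j,\qquad \|w\|_4\leq C\ep^{3/4}.
\end{equation}

We evaluate $z_j$ in the $j$-th inner picture. Multiply \eqref{projected} by $\chi$ and apply $I_e$. Since $I_e(L_j(\chi w))=0$ by Lemma \ref{force},
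\[ I_e(z_j)=I_e\left(\chi\,\E^{\ep v_j}(\Theta_\ep)\right)+I_e\left(\chi(L_\ep-L_j)w\right)-I_e\left([L_j,\chi]w\right)+I_e\left(\chi Q(w)\right). \]
The fields in the second and third terms are supported in $\{s\leq2d/\ep\}$ and are bounded by $C\ep s\cdot\ep^{3/4}s^{-9/4}$. By \eqref{Ibound}, these terms are $O(\ep^{7/4}|\log\ep|)$. The fourth term is $O(\ep^{3/2})$. For the first term, Lemma \ref{error} and \eqref{Ibound} allow us to use dominated convergence. With \eqref{forceeq} and \eqref{bc}, we obtain
\begin{equation}\label{obstruction}
\ep^{-1}I_e(z_j)=-16\pi\,v_j^{-1}\,d(m_jV_0+q_j\phi_0)(p_j)\cdot e+o(1),
\end{equation}
uniformly in $p$. Recall that $z_j=0$ if and only if $I_e(z_j)=0$ for all $e$.

Suppose (1) holds. Choose the normal coordinates smoothly in $p$. Identify the manifolds for different $p$ by compactly supported diffeomorphisms that depend smoothly on $p$ and match these coordinates. For fixed $\ep$, the maps $\F$ and $\mathcal R_\ep$ then depend continuously on $p$, and so do $w$ and $z_j$. The leading term of \eqref{obstruction}, viewed as a map from $p$ to $\R^{3N}$, has a nondegenerate zero at $p^*$. By the Brouwer degree, there is a choice $p=p(\ep)\to p^*$ for which all $z_j$ vanish.

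Suppose (2) holds, and take $p=p^*$. The symmetries act orthogonally in the normal coordinates. The cutoffs are radial and the $\mathcal R_j$ commute with $O(3)$, so the fixed point iteration, started at zero, consists of invariant fields. The linear form $e\mapsto I_e(z_j)$ is then invariant under the stabilizer of $p_j^*$. It must vanish, and again $z_j=0$.

In either case $\F(w)=0$. The operator $P_{G_\ep+h}$ differs from $P_\ep$ by $O(\ep^{3/4})$ in norm, so it is injective by Lemma \ref{linear}. By \eqref{gaugeeq}, $\beta_{G_\ep}h=0$, and hence $\E(\Theta_\ep+w)=0$.

Elliptic regularity shows that $w$ is smooth, also on $\R^2\times S^2$ near each horizon. The horizons are therefore regular. Their surface gravities are determined by the periods of $\tau$, which have not changed. The positivity of $V$, the asymptotics and the convergence follow from \eqref{projected}.

Finally, if $\phi_0=0$ and all $q_j=0$, then $L$ does not couple $h$ and $a$, and the $I_e$ involve only $f_1$. The whole construction can then be carried out with $a=0$.
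\end{proof}

\section{Spacetimes with many black holes}

In this section, we apply Theorem \ref{gluing} to two backgrounds.

\subsection{Round infinity}

\begin{theorem}\label{round}
There is a $\lambda_0>0$ with the following property. Let $0<|\lambda|<\lambda_0$, let $N\geq1$, and let $\mu_1,\dots,\mu_N\in(-1,1)$ be distinct. For every sufficiently large $\kappa$, there is a solution of \eqref{static} on $\R^3$ minus $N$ balls, with $N$ regular horizons of surface gravity $\kappa$. Its conformal infinity is that of anti-de Sitter space, and $\phi=\lambda\cos\theta$ at infinity. As $\kappa\to\infty$, the $j$-th black hole converges after rescaling to a Reissner--Nordstr\"om solution with $q/m=\mu_j$.
\end{theorem}

\begin{proof}
Anti-de Sitter space has $V=\sqrt{1+r^2}$ and $g=V^{-2}dr^2+r^2g_{S^2}$. The corresponding metric $G_{\mathrm{AdS}}$ is hyperbolic, so it is nondegenerate by Lemma \ref{nondeg}. The dipole field (see \cite{hr})
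\[ \phi_*=\frac2\pi\left[\left(1+\frac1{r^2}\right)\arctan r-\frac1r\right]\cos\theta \]
is smooth and solves $\dv(V^{-1}\nabla\phi_*)=0$. It tends to $\cos\theta$ at infinity, where its field strength is $O(\rho^2)$. Near the origin, $\phi_*=\frac4{3\pi}r\cos\theta+O(r^3)$.

As in \cite{cd}, apply the implicit function theorem to \eqref{gauged} with $\bar\Theta=(G_{\mathrm{AdS}},\lambda\phi_*d\tau)$. Since $\E(\bar\Theta)=O(\lambda^2\rho^4)$, we obtain a zero $w$ of $\F$ with norm $O(\lambda^2)$. For small $\lambda$, the operators $L$ and $P$ of $\Theta_0=\bar\Theta+w$ remain invertible. By \eqref{gaugeeq} and interior Schauder estimates, $\Theta_0$ is a nondegenerate background. It has the required data at infinity.

Fix a small ball about the origin on which $d\phi_*\neq0$. On this ball,
\[ V_0=\sqrt{1+r^2}+O(\lambda^2),\qquad \phi_0=\lambda\phi_*+O(\lambda^2). \]
Choose $\lambda_0$ so small that $d\phi_0\neq0$ on the ball, and that for every $|\mu|\leq1$ the function $V_0+\mu\phi_0$ has a nondegenerate minimum $p(\mu)$ in it. If $p(\mu)=p(\mu')$, then $(\mu-\mu')\,d\phi_0=0$ at this point, so $\mu=\mu'$. The points $p_j^*=p(\mu_j)$ are therefore distinct.

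Put $q_j=\mu_jm_j$, and choose $m_j$ so that $\kappa(m_j,q_j)=1$. Case (1) of Theorem \ref{gluing}, with $\ep=1/\kappa$, gives the solution.
\end{proof}

We note that $\lambda_0$ does not depend on $N$. A single choice of data at infinity, arbitrarily close to that of anti-de Sitter space, is thus attained with every number of black holes. The electric potentials of the different horizons are not required to agree.

\subsection{Flat infinity}

\begin{theorem}\label{torus}
Let $(\mathbb T^2,g_{\mathbb T})$ be a flat torus and let $N\geq1$. For every sufficiently large $\kappa$, there is a solution of \eqref{static} with $\phi=0$ on a solid torus minus $N$ balls, with $N$ regular spherical horizons of surface gravity $\kappa$ and conformal infinity $-dt^2+g_{\mathbb T}$.
\end{theorem}

\begin{proof}
After a common rescaling of $t$ and $g_{\mathbb T}$, we may write $g_{\mathbb T}=d\theta^2+dz^2$, with the identifications
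\[ (\theta,z)\sim(\theta+\tfrac{4\pi}3,z)\sim(\theta+\theta_0,z+z_0),\qquad z_0>0. \]
The Horowitz--Myers soliton \cite{hm} with this infinity is
\[ G_0=r^2(d\tau^2+dz^2)+\frac{dr^2}{r^2-r^{-1}}+(r^2-r^{-1})\,d\theta^2,\qquad r\geq1. \]
The $\theta$-circle closes smoothly at $r=1$, so $\Sigma$ is a solid torus with core circle $\{r=1\}$. The curvature operator is diagonal in the coordinate 2-planes, with eigenvalues $-1+r^{-3}$ and $-1-\frac12r^{-3}$. Lemma \ref{nondeg} therefore applies.

Let $p_j^*$ be the point of the core with $z=jz_0/N$, and let $m_j=\frac14$, $q_j=0$. These points are permuted by the compact group generated by the rotations in $\theta$ and the two maps
\[ (\theta,z)\mapsto(\theta+\theta_0/N,\,z+z_0/N),\qquad (\theta,z)\mapsto(-\theta,-z). \]
The rotations fix $p_j^*$, and the only tangent vectors they fix are those along the core. These are reversed by a conjugate of the last map that fixes $p_j^*$. Case (2) of Theorem \ref{gluing}, with $\ep=1/\kappa$, completes the proof.
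\end{proof}

\begin{cor}
Let $(\mathbb T^2,g_{\mathbb T})$ be a flat torus and let $N_0\geq1$. For every sufficiently short circle $S^1$ and every $1\leq N\leq N_0$, the flat torus $S^1\times\mathbb T^2$ is the conformal infinity of a smooth conformally compact Einstein 4-manifold of Euler characteristic $2N$.
\end{cor}

\begin{proof}
Let $2\pi/\kappa$ be the length of the circle, and give $\tau$ this period in the solution of Theorem \ref{torus}. All horizons have the same surface gravity, so $G$ closes smoothly at all of them. It satisfies $\Ric_G=-3G$. The fixed set of the circle action consists of $N$ two-spheres, so the Euler characteristic is $2N$.
\end{proof}

\end{document}
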